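# Higher convexity of amoebas: Henriques' conjecture in tori, in reductive groups, and over valued fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Henriques' conjecture that the complement of the amoeba of a variety of pure codimension $k$ is $(k-1)$-convex. It was known for complete intersections. We prove it for all closed analytic subsets of all connected complex reductive groups $G$, with amoebas taken in $G/K$, and we determine exactly which submanifolds of $G/K$ can replace affine planes. We prove the corresponding statement for tropicalizations over every valued field. We also answer Mikhalkin's question on the linking map of an amoeba.

## 1. Introduction

### Known results

The amoeba of $V\subset(\mathbb C^\times)^n$ is its image $A\subset\mathbb R^n$ under $\operatorname{Log}(z)=(\log|z_1|,\dots,\log|z_n|)$. If $V$ is a hypersurface, the components of $\mathbb R^n\setminus A$ are convex [GKZ]. Responding to a question of Sturmfels, Henriques [He] proposed an extension to higher codimension. It uses a homological notion of convexity that goes back to Gromov [Gr].

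**Henriques' conjecture.** *If $V$ has pure codimension $k$, then $\mathbb R^n\setminus A$ is $(k-1)$-convex. That is, for every affine $k$-plane $L$, the map $\tilde H_{k-1}(L\setminus A)\to\tilde H_{k-1}(\mathbb R^n\setminus A)$ is injective.*

Homology has integer coefficients unless stated otherwise.

Henriques proved that the kernel contains no nonzero class whose winding numbers around the points of $L\cap A$ are all nonnegative. A local version is due to Mikhalkin [Mi] and Rashkovskii [Ra]. Bushueva and Tsikh [BT] proved the conjecture for complete intersections. The general case is recorded as open in [NS], and to my knowledge it has remained so.

Nisse and Sottile [NS] conjectured the same property for tropical varieties. They proved it for curves, for hypersurfaces, and for tropicalizations of complete intersections over the complex Puiseux field. Adiprasito and Babaee [AB] showed that it fails for some positively weighted balanced fans, which leaves the question of tropicalizations of actual varieties.

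Mikhalkin and Shkolnikov [MS] introduced non-commutative amoebas, using the map $\mathrm{PSL}_2(\mathbb C)\to\mathbb H^3$. They proved that the amoeba of an algebraic surface has convex complement. For analytic surfaces, Petrov and Shkolnikov [PS] left open even whether the complement is connected. Delloque and Kaveh [DK] proved a convexity theorem for hypersurfaces in $\mathrm{GL}_n$, using the two-sided quotient by $\mathrm U(n)$.

### New results

Let $G$ be a connected complex reductive group of dimension $n$, and $K$ a maximal compact subgroup with Lie algebra $\mathfrak k$. Let
$$\kappa:G\to X=G/K,\qquad o=\kappa(1).$$
The map $\kappa$ is proper, and $X$ is a nonpositively curved symmetric space diffeomorphic to $\mathbb R^n$. The *amoeba* of a closed analytic set $V\subset G$ is the closed set $A=\kappa(V)$.

A **$k$-plane** in $X$ is a submanifold $g\exp(i\mathfrak s)\,o$, where $g\in G$ and $\mathfrak s\subset\mathfrak k$ is a Lie subalgebra of dimension $k$. It is *flat* if $\mathfrak s$ is abelian. The $1$-planes are the geodesics. For $G=(\mathbb C^\times)^n$ we have $\kappa=\operatorname{Log}$, and the $k$-planes are all the affine $k$-planes, rational or not.

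**Theorem A.** *Let $V\subset G$ be a closed analytic subset of pure codimension $k\ge1$. For every $k$-plane $L$, the map*
$$\tilde H_{k-1}(L\setminus A)\longrightarrow\tilde H_{k-1}(X\setminus A)\tag{1}$$
*is injective. In particular, Henriques' conjecture is true.*

The class of planes cannot be enlarged, even to all totally geodesic submanifolds. On the other hand, non-commutativity can force a stronger conclusion.

**Theorem B.** *Let $1\le k\le n-1$.*

1. *Let $L\subset X$ be a connected, noncompact, properly embedded smooth $k$-manifold without boundary. If $L$ is not a $k$-plane, then (1) fails to be injective for some irreducible algebraic $V$ of codimension $k$.*
2. *In Theorem A, suppose that every $\mathrm{Ad}$-invariant alternating $k$-form on $\mathfrak k$ vanishes on $\mathfrak s$. Then $\tilde H_{k-1}(L\setminus A)=0$. This hypothesis holds whenever $G$ is semisimple and $L$ is flat.*

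For $k=1$, part 2 says that *the amoeba of any closed analytic hypersurface in any semisimple group has convex, possibly empty, complement.* This contains the convexity theorem of [MS] and answers the question in [PS].

**Theorem C.** *Let $F$ be a field of any characteristic with a non-archimedean absolute value, possibly trivial. Let $V\subset\mathbb G_{m,F}^n$ be a closed subvariety of pure codimension $k\ge1$. Then $\mathbb R^n\setminus\operatorname{Trop}V$ is $(k-1)$-convex.*

Thus the Nisse–Sottile conjecture holds for all realizable tropical varieties. Higher convexity is therefore an obstruction to realizability that depends neither on the field nor on the weights.

Finally, let $V\subset(\mathbb C^\times)^n$ be smooth of dimension $d=n-k$. Linking numbers define a map
$$\iota:\tilde H_{k-1}(\mathbb R^n\setminus A)\cong H^d_c(A)\xrightarrow{\ \operatorname{Log}^*\ }H^d_c(V)\cong H_d(V).$$
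Mikhalkin [Mi, §1] asked whether $\iota$ is injective, noting that this was unknown even for plane curves. For hypersurfaces, injectivity follows from the homological independence of the tori lying over different components of the complement. Lushin and Pochekutov [LP] proved that independence for plane curves whose amoebas have maximal area.

**Theorem D.** *Let $V\subset G$ be a closed analytic hypersurface, and let $x_1,\dots,x_r$ lie in distinct components of $X\setminus A$. Then the cycles $\kappa^{-1}(x_j)$ are linearly independent in $H_n(G\setminus V;\mathbb C)$.*

*Consequently $\iota$ is injective for every smooth hypersurface. For each $2\le k\le n-1$, there is a smooth irreducible algebraic $V$ for which it is not injective.*

The idea behind Theorem A is to use holomorphic top forms on $V$ in place of equations for $V$. Each such form pushes forward to a closed current supported on $A$, which can be linked with cycles in the complement. The Oka–Weil theorem supplies enough forms to separate the compact pieces of $L\cap A$.

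## 2. Standard tools

**(T1)** Integration over a pure-dimensional analytic set is a closed current with locally finite mass (Lelong; see [De, Ch. III]).

**(T2)** In a Stein manifold $G$, every closed analytic set is the common zero set of a family of global holomorphic functions. A compact $\mathcal O(G)$-convex set has a basis of compact $\mathcal O(G)$-convex neighbourhoods. Hence, by the Oka–Weil theorem, a function holomorphic near such a set is a limit of elements of $\mathcal O(G)$, uniformly on some neighbourhood of the set [Hö, Chs. V, VII].

**(T3)** On an oriented manifold, a compactly supported closed form that pairs to zero with all closed forms has a compactly supported primitive. If $B$ is an open $d$-ball, integration over $B$ is an isomorphism $H^*_{cv}(Y\times B)\to H^{*-d}(Y)$. Here $cv$ denotes forms whose support is proper over $Y$ [BoT, §§5–6].

**(T4)** A closed subgroup $S\subset K$ is the stabilizer of a vector in a real orthogonal representation of $K$. Every character of $S$ occurs in a unitary representation of $K$ [BtD, III.4].

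**(T5)** If $L$ is an oriented $k$-manifold and $C\subset L$ is closed, local degree identifies $H_k(L,L\setminus C)$ with the compactly supported locally constant functions $C\to\mathbb Z$ [Br, VI.7].

Let $L\cong\mathbb R^k$ be a $k$-plane and $A$ a closed set. Call a compact $k$-submanifold with boundary $D\subset L$ *admissible* if $D\cap A\ne\emptyset$ and $\partial D\cap A=\emptyset$. Apply (T5) and surround each nonzero level set by such a domain. This shows that every class in $\tilde H_{k-1}(L\setminus A)$ has the form $\sum m_j[\partial D_j]$ with the $D_j$ admissible and pairwise disjoint. Injectivity of (1) therefore follows from this statement:

> $(*)$ If $D_1,\dots,D_r$ are pairwise disjoint and admissible, then the classes $[\partial D_j]$ satisfy no nontrivial integer relation in $\tilde H_{k-1}(X\setminus A)$.

## 3. Proof of Theorem A

The case $k=n$ is trivial, so let $d=n-k\ge1$. After translating $V$, we may assume $L=\exp(i\mathfrak s)\,o$.

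Embed $G$ as a closed subgroup of $\mathrm{SL}_N(\mathbb C)$ with $K\subset \mathrm{SU}(N)$, and let $\|g\|$ be the Hilbert–Schmidt norm. Fix an invariant inner product on $\mathfrak k$. Put $\mathfrak m=\mathfrak s^\perp$ and $M=\kappa^{-1}(L)$.

The submanifold $L$ is complete and totally geodesic, so its normal exponential map is a diffeomorphism onto $X$. This gives coordinates
$$\mathfrak s\times\mathfrak m\times K\xrightarrow{\ \sim\ }G,\qquad(x,y,u)\mapsto e^{ix}e^{iy}u .$$
In them $X=\mathfrak s\times\mathfrak m$, $L=\{y=0\}$, and $|y|$ is the distance to $L$. We use the same symbol for a form on $X$ and its pullback to $G$.

Let $H\subset G$ be the connected subgroup with Lie algebra $\mathfrak s_{\mathbb C}$. It need not be closed. It is generated by $\exp\mathfrak s$ and the transvections $\exp i\mathfrak s$, all of which preserve $L$. Hence $M$ and the function $|y|$ are invariant under left multiplication by $H$.

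Let $\theta_1,\dots,\theta_d$ be the coordinates, in a basis of $\mathfrak m$, of the $\mathfrak m_{\mathbb C}$-component of $dg\,g^{-1}$. Put
$$\omega=\theta_1\wedge\dots\wedge\theta_d .$$
This holomorphic form is right invariant, and its kernel is the tangent distribution of the left $H$-orbits. It is also left $H$-invariant, because $\operatorname{ad}\mathfrak s$ acts on $\mathfrak m$ by skew-symmetric, hence traceless, maps.

By Cartan's formula, the holomorphic $(d+1)$-form $d\omega$ is annihilated by that distribution, which has complex codimension $d$. So $d\omega=0$.

### Holomorphic convexity

**Lemma 1.** *The compact set $M_R=\{g\in M:\|g\|\le R\}$ is $\mathcal O(G)$-convex.*

*Proof.* Write $M_R=\exp(iC)K$ with $C\subset\mathfrak s$ compact, and assume it is nonempty. Let $g_0=e^{i\xi}u_0$, with $\xi\in\mathfrak k$ and $u_0\in K$, lie in the hull of $M_R$. Composing with linear functionals shows that
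$$|\Psi(g_0)|\le\max_{M_R}|\Psi|\tag{2}$$
for every holomorphic map $\Psi$ from $G$ to a Hermitian vector space. In particular $\|g_0\|\le R$. It remains to show that $\xi\in\mathfrak s$.

Let $S$ be the closure of the group generated by $\exp\mathfrak s$, and let $\bar{\mathfrak s}$ be its Lie algebra. By continuity $S$ preserves $\mathfrak s$, so $[\bar{\mathfrak s},\mathfrak s]\subset\mathfrak s$. Thus $\exp\mathfrak s$, and hence $S$, acts trivially on $\bar{\mathfrak s}/\mathfrak s$. Therefore $[\bar{\mathfrak s},\bar{\mathfrak s}]\subset\mathfrak s$.

By (T4), take a vector $v$ with stabilizer $S$ in a real orthogonal representation, and complexify the representation. For $\eta\in\mathfrak k$, the odd powers of $\eta$ act by real skew-symmetric matrices. So
$$|(e^{i\eta}u)^{-1}v|^2=\langle\cosh(2i\eta)v,v\rangle\ge|v|^2,$$
with equality exactly when $\eta v=0$. Applying (2) to $\Psi(g)=g^{-1}v$ gives $\xi\in\bar{\mathfrak s}$.

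Now take a character of $S$ with differential $i\lambda$. By (T4), some unitary representation of $K$ contains a unit vector $v_\lambda$ on which $S$ acts by this character. For $\eta\in\bar{\mathfrak s}$ we have $|(e^{i\eta}u)^{-1}v_\lambda|=e^{\lambda(\eta)}$. Thus (2) gives
$$\lambda(\xi)\le\max_C\lambda .$$
These functionals $\lambda$ form a full lattice in the annihilator of $[\bar{\mathfrak s},\bar{\mathfrak s}]$ in $\bar{\mathfrak s}^*$. By homogeneity and continuity, the inequality holds on the whole annihilator. In particular $\lambda(\xi)\le0$ for every $\lambda$ vanishing on $\mathfrak s$. Hence $\xi\in\mathfrak s$. ∎

### Linking functionals

Let $D_1,\dots,D_r\subset L$ be pairwise disjoint and admissible. The sets $Z_j=V\cap\kappa^{-1}(D_j)$ are nonempty, compact, pairwise disjoint, and open in $V\cap M$.

Choose smooth functions $\chi_j(x)\ge0$ with compact support in the interior of $D_j$, equal to $1$ near $D_j\cap A$. Choose an open ball $B\subset\mathfrak m$ about $0$ so small that every set $\operatorname{supp}(d\chi_j)\times\bar B$ misses $A$. Let $\tau$ be a $d$-form in the variable $y$, with compact support in $B$ and integral $1$. Define
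$$\Lambda_j(f)=\int_V\chi_j\,\tau\wedge f\omega,\qquad f\in\mathcal O(G).$$

The form $d(f\omega)$ has type $(d+1,0)$, so it restricts to zero on $V_{\rm reg}$. By (T1),
$$\int_V d\gamma\wedge f\omega=0\tag{3}$$
for every compactly supported $(d-1)$-form $\gamma$ on $X$.

It follows that **$\Lambda_j$ does not depend on $\tau$**. Indeed, two choices differ by $d\sigma$ with $\sigma$ compactly supported in $B$, and $\chi_j\,d\sigma=d(\chi_j\sigma)$ near $A$.

**Lemma 2.** *If $\sum m_j[\partial D_j]=0$ in $\tilde H_{k-1}(X\setminus A)$, then $\sum m_j\Lambda_j=0$.*

*Proof.* Let $\eta$ be a closed $(k-1)$-form on $X\setminus A$. By Stokes' theorem, $\int_{\mathfrak s\times\{y\}}d\chi_j\wedge\eta$ is independent of $y\in B$. At $y=0$ it equals $-\int_{\partial D_j}\eta$, by Stokes' theorem for $(1-\chi_j)\eta$ on $D_j$. Therefore
$$\int_X d\chi_j\wedge\tau\wedge\eta=\pm\int_{\partial D_j}\eta,$$
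with a sign independent of $j$.

Put $\alpha=\sum m_j\chi_j\tau$. The form $d\alpha$ has compact support in $X\setminus A$, and it pairs to zero with every such $\eta$. By (T3), $d\alpha=d\beta$ with $\beta$ compactly supported in $X\setminus A$.

Since $d<n$, we have $H^d_c(X)=0$. So $\alpha-\beta=d\gamma$ with $\gamma$ compactly supported. The pullback of $\beta$ vanishes near $V$, and (3) gives $\int_V\alpha\wedge f\omega=0$. ∎

The next lemma plays the role of Henriques' positivity theorem.

**Lemma 3.** *For each $j$ we have $\Lambda_j(1)\neq0$.*

*Proof.* Choose a smooth radial function $\psi(y)\ge0$ with compact support in $B$ and $\psi(0)>0$. Put
$$\Phi=\psi\; i^{d^2}\omega\wedge\bar\omega .$$
The forms $d\psi$, $\omega$ and $\bar\omega$ are all annihilated by the tangent spaces of the $H$-orbits. These spaces have real codimension $2d$, so $d\Phi=0$.

*Step 1: $\int_V\chi_j\Phi>0$.* The integrand is nonnegative. Let $g_0$ maximize $\|g\|$ on $Z_j$. Near $g_0$, choose a holomorphic submersion $z$ to $\mathbb C^d$ whose fibres are the local $H$-orbits, with $z(g_0)=0$. Then $\omega$ is a nowhere vanishing multiple of $dz_1\wedge\dots\wedge dz_d$.

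Near $g_0$, the analytic set $V\cap z^{-1}(0)$ lies in $V\cap M$, hence in $Z_j$. If it had positive dimension at $g_0$, it would contain a nonconstant holomorphic disc centred at $g_0$. The function $\|g\|^2$ on this disc would be maximal at the centre, which is impossible.

So $z|_V$ is finite near $g_0$, and therefore has rank $d$ at regular points arbitrarily close to $g_0$. At these points the integrand is positive.

*Step 2: $\int_V\chi_j\Phi$ is a multiple of $\Lambda_j(1)$.* Work on $\mathfrak s\times B\times K$, and write $I$ for integration over $B$. Restriction to $x=0$ identifies $H^d(\mathfrak s\times K)$ with $H^d(K)$.

Since $\omega$ is closed, it is cohomologous to the pullback of its restriction to $y=0$. Hence $I(\tau\wedge\omega)$ has class $\pm[\omega|_K]$.

The form $I(\Phi)|_K$ is right invariant, because $\Phi$ is right $K$-invariant. An element $s\in\exp\mathfrak s$ acts on $\{x=0\}$ by $(y,u)\mapsto(\operatorname{Ad}_sy,su)$. The vector fields generating this action annihilate $\Phi$, and they project to the generators of the left action on $K$. So the latter annihilate $I(\Phi)|_K$. A right invariant $d$-form on $K$ with this property is a constant multiple of $\omega|_K$.

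By (T3), it follows that
$$\Phi=c\,\tau\wedge\omega+d\Gamma$$
for a constant $c$ and a form $\Gamma$ whose support in $\mathfrak s\times B\times K$ is proper over $\mathfrak s\times K$. The form $\chi_j\Gamma$ has compact support, and $d\chi_j\wedge\Gamma$ vanishes near $V$. By (T1), $\int_V\chi_j\,d\Gamma=0$. Thus $0<\int_V\chi_j\Phi=c\,\Lambda_j(1)$. ∎

### Proof of $(*)$

Suppose $\sum m_j[\partial D_j]=0$. Choose $R$ so large that $M_R$ contains every $Z_j$. By Lemma 1 and (T2), the compact set $V\cap M_R$ is $\mathcal O(G)$-convex.

The subset $Z_1$ is open and closed in $V\cap M_R$. By (T2), there are $f_\nu\in\mathcal O(G)$ converging uniformly to $1$ on a neighbourhood $U_1$ of $Z_1$, and uniformly to $0$ on neighbourhoods $U_j$ of $Z_j$ for $j\ne1$.

Choose $\tau$ with support so close to $0$ that $V\cap\operatorname{supp}(\chi_j\tau)\subset U_j$ for all $j$. This is possible by compactness, and it does not change the $\Lambda_j$. By (T1), $\Lambda_1(f_\nu)\to\Lambda_1(1)$, and $\Lambda_j(f_\nu)\to0$ for $j\neq1$.

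Lemma 2 now gives $m_1\Lambda_1(1)=0$, and Lemma 3 gives $m_1=0$. The same argument applies to every $m_j$. This proves Theorem A. ∎

## 4. Proof of Theorem B

### Part 2

Every class in $H^k(K;\mathbb R)$ is represented by a bi-invariant form $\eta$. By hypothesis $\eta$ vanishes on $\mathfrak s$, which means that $\eta\wedge\omega|_K=0$. By Poincaré duality, $\omega|_K$ is exact. Since $G$ deformation retracts to $K$, we have $\omega=d\beta$ on $G$.

Suppose an admissible domain $D_1$ exists. The form $\chi_1\tau$ is compactly supported and closed near $V$, so (T1) gives
$$\Lambda_1(1)=\int_V\chi_1\tau\wedge d\beta=0.$$
This contradicts Lemma 3. So there are no admissible domains, and $\tilde H_{k-1}(L\setminus A)=0$.

Now let $G$ be semisimple and $\mathfrak s$ abelian. Then $\mathfrak s$ is tangent to a maximal torus $T$ of the compact universal cover $\tilde K$. The inclusion $T\to\tilde K$ is a pointwise product of loops, so it is null-homotopic. A bi-invariant $k$-form therefore restricts to an exact invariant form on $T$, and such a form is zero. ∎

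### Part 1

Translate a point of $L$ to $o$, and write $T_oL=i\mathfrak s$. For now $\mathfrak s\subset\mathfrak k$ is only a subspace. Let $\varphi$ be a smooth real function near $o$ that vanishes on $L$, and write
$$\varphi(e^{i\xi}o)=\lambda(\xi)+Q(\xi)+O(|\xi|^3),$$
with $\lambda$ linear and $Q$ quadratic.

For $\zeta=a+ib$ with $a,b\in\mathfrak k$, the Campbell–Hausdorff formula gives $e^\zeta o=e^{i\xi}o$ with $\xi=b+\frac12[a,b]+O(|\zeta|^3)$. Hence
$$\varphi(e^\zeta o)=\operatorname{Re}P(\zeta)+\mathcal L(\zeta)+O(|\zeta|^3).\tag{4}$$
Here $P$ is a holomorphic polynomial of degree at most $2$, with $P(0)=0$ and linear part $-i\lambda$. The Hermitian form $\mathcal L$ is
$$\mathcal L(\zeta)=\tfrac12\big(\lambda([a,b])+Q(a)+Q(b)\big).$$

Suppose that $\mathcal L$ vanishes on $\mathfrak s_{\mathbb C}$ for every $\varphi$. Taking $b=0$ shows that $Q|_{\mathfrak s}=0$ for every $\varphi$, so the second fundamental form of $L$ vanishes at $o$. It then follows that $[\mathfrak s,\mathfrak s]\subset\mathfrak s$. If this held at every point, $L$ would be complete, connected and totally geodesic, with $\mathfrak s$ a subalgebra. So $L$ would be a $k$-plane.

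We can therefore choose the point, the function $\varphi$, and $\zeta_0\in\mathfrak s_{\mathbb C}$ so that $\mathcal L(\zeta_0)>0$. Here $\lambda\ne0$, since otherwise $\varphi|_L=0$ would force $Q|_{\mathfrak s}=0$.

Choose a complex subspace $W\subset\ker\lambda_{\mathbb C}$ of dimension $d=n-k$ with $W\cap\mathfrak s_{\mathbb C}=\mathbb C\zeta_0$. Add to $\varphi$ a large multiple of the sum of squares of local defining functions of $L$. This adds to $\mathcal L$ a large positive semidefinite form with kernel $\mathfrak s_{\mathbb C}$. So we may assume that $\mathcal L$ is positive definite on $W$.

Choose regular functions $f_1,\dots,f_k$ on $G$, vanishing at $1$, whose differentials at $1$ have common kernel $W$, and with $f_1(e^\zeta)=P(\zeta)+O(|\zeta|^3)$. For a regular function $f$, let $f^*$ be the regular function equal to $\bar f$ on $K$. Let $h$ be the regular function equal to $\|g-1\|^2$ on $K$. Put
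$$f=f_1-C_1\sum_{j=1}^kf_jf_j^*-C_2h^2 .$$

The left side of (4) vanishes for $\zeta=a\in\mathfrak k$. Therefore
$$\operatorname{Re}f(e^a)=-\mathcal L(a)-C_1\sum|df_j(a)|^2+O(|a|^3).$$
For large $C_1$ the quadratic part is negative definite. Taking $C_2$ large then gives $\operatorname{Re}f<0$ on all of $K\setminus\{1\}$.

Let $V$ be the irreducible component through $1$ of $\{f=f_2=\dots=f_k=0\}$. It is smooth at $1$ with tangent space $W$, and $V\cap K=\{1\}$.

On $V$ we have $f_1(1-C_1f_1^*)=C_2h^2$, so $f_1=O(|\zeta|^4)$ near $1$. By (4), $\varphi\circ\kappa>0$ on a punctured neighbourhood of $1$ in $V$. Since $\kappa$ is proper and $V\cap K=\{1\}$, there is a neighbourhood $U$ of $o$ such that $\varphi>0$ on $(A\cap U)\setminus\{o\}$.

Let $D\subset L\cap U$ be a small disc about $o$. It meets $A$ only at $o$, and its class in $H_k(L,L\setminus A)$ is nonzero. As $L$ is connected and noncompact, $H_k(L)=0$. So $[\partial D]\ne0$ in $\tilde H_{k-1}(L\setminus A)$. Pushing the interior of $D$ into $\{\varphi<0\}$ shows that $\partial D$ bounds in $X\setminus A$. ∎

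## 5. Proof of Theorem C

We replace the integrals $\Lambda_j$ by constant terms of traces. In characteristic $p$ we take the traces in Witt vectors, so that integer multiplicities are not lost.

We use the following standard facts [Gu], [McS].

- Tropicalization is unchanged by valued field extension. So we may assume that $F$ is complete and algebraically closed, with $|F^\times|=\mathbb R_{>0}$.
- Then $\Sigma=\operatorname{Trop}V=\{\log|v|:v\in V(F)\}$ is a finite polyhedral complex of pure dimension $d=n-k$.
- Tropicalization commutes with taking the closure of the image under a monomial map.
- A Laurent polynomial has a zero $y$ with $\log|y|=q$ exactly when no single term strictly dominates at $q$ (Kapranov's theorem).

Again we may assume $d\ge1$. Call $L$ *generic* if $L=\pi^{-1}(b)$, where $\pi:\mathbb R^n\to\mathbb R^d$ is an integer linear map that is injective on every cell of $\Sigma$, and $b$ is not in the image of any cell of dimension less than $d$.

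**Proposition 4.** *If $L$ is generic, then small spheres in $L$ around the points of $L\cap\Sigma$ satisfy no nontrivial integer relation in $\tilde H_{k-1}(\mathbb R^n\setminus\Sigma)$.*

*Proposition 4 implies Theorem C.* Let $L$ be arbitrary, and let $D_1,\dots,D_r\subset L$ be pairwise disjoint and admissible for $\Sigma$. For affine maps $\phi$ close to the identity, $\phi(\partial D_j)$ is homologous to $\partial D_j$ in $\mathbb R^n\setminus\Sigma$.

Fix $j$. We can choose such a $\phi$ so that $\phi(L)$ is generic and $\phi(D_j)$ meets $\Sigma$. To do so, first make the direction of the plane rational and transverse to all cells. Then move a point of $D_j\cap\Sigma$ to a nearby general point of a $d$-cell. Proposition 4 gives $[\partial D_j]\neq0$.

Consequently $\phi(D_j)$ meets $\Sigma$ for every $j$ and every $\phi$ close to the identity. Choose one such $\phi$ with $\phi(L)$ generic. The classes $[\partial D_j]$ are then sums over disjoint nonempty sets of small spheres, and $(*)$ follows. ∎

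We now prove Proposition 4. Write $T=\mathbb G_m^n$ and $T'=\mathbb G_m^d$, and also write $\pi:T\to T'$ for the monomial map.

**Step 1: the map $V\to T'$ is finite.** Let $V'$ be an irreducible component of $V$, with its reduced structure. It dominates $T'$, because $\pi(\operatorname{Trop}V')$ has dimension $d$.

For a monomial $w$ on $T$, the closure of $(\pi,w)(V')$ is a hypersurface $\sum_{i=0}^m a_i(y)t^i=0$, with $m\ge1$ and $a_m\ne0$. Its tropicalization has finite fibres over $\mathbb R^d$. If $a_m$ were not a monomial, this tropicalization would contain a vertical ray over each point of $\operatorname{Trop}\{a_m=0\}$. So $a_m$ is a unit, and $w|_{V'}$ is integral over $F[T']$. This proves finiteness.

We can therefore list the fibre over each $y\in T'(F)$, with repetitions, as $v_1(y),\dots,v_e(y)$, in such a way that
$$P_g(y,t)=\prod_{l=1}^e\big(t-g(v_l(y))\big)\in F[T'][t]\qquad\text{for all }g\in F[T].$$

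Here is the construction. For each component $V'$, take all embeddings of $F(V')$ over $F(T')$ into an algebraic closure, each repeated according to the inseparable degree. They send $F[V']$ into the integral closure of $F[T']$. Extend evaluation at $y$ to that integral closure and compose; this gives the points $v_l(y)$.

Then $P_g$ is the product of the characteristic polynomials of $g$ on the components. Its coefficients lie in $F[T']$ by normality. The identity $P_g(\pi(v),g(v))=0$, valid for all $g$ and all $v\in V(F)$, shows that every point of the fibre is listed.

**Step 2: separating the sheets.** For $Q\subset\mathbb R^d$, put $Y_Q=\{y\in T'(F):\log|y|\in Q\}$, and let $V_Q\subset V(F)$ be its preimage.

Fix $q\in\mathbb R^d$, and let $x_1,\dots,x_r$ be the points of $\Sigma$ over $q$. For a small closed cube $Q$ centred at $q$, the set $\Sigma\cap\pi^{-1}(Q)$ is a disjoint union of small compact neighbourhoods $U_j$ of the $x_j$. Let $\epsilon_j:V_Q\to\{0,1\}$ be the indicator function of $\{\log|v|\in U_j\}$. We claim that, for small $Q$:

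- **(a)** $\epsilon_j$ is a uniform limit on $V_Q$ of elements of $F[T]$.
- **(b)** The number $n_j$ of indices $l$ with $\epsilon_j(v_l(y))=1$ is positive and independent of $y\in Y_Q$.

Choose $a\in\mathbb Z^n$ with the numbers $\langle a,x_j\rangle$ distinct. Shrink $Q$ so that the sets $\langle a,U_j\rangle$ lie in disjoint closed intervals. Let $w=z^a/c$, where $\log|c|$ lies outside these intervals. Each $\epsilon_j$ is the difference of the indicator functions of two sets of the form $\{|w|<1\}$, so it suffices to treat such sets.

As $N\to\infty$, the functions $1/(1-w^N)$ converge uniformly on $V_Q$ to the indicator function of $\{|w|<1\}$. Put $g=1-w^N$. The Laurent polynomial $P_g(y,0)$ has no zero on $Y_Q$, so one of its terms strictly dominates throughout $Q$. By a geometric series, its inverse is a uniform limit of Laurent polynomials on $Y_Q$. The identity $P_g(y,g)=0$ writes $1/g$ as an element of $F[T]$ divided by $P_g(y,0)$. Elements of $F[T]$ are bounded on $V_Q$, so (a) follows.

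Similarly, $P_w(y,t)$ has no zero on $Y_Q\times\{|t|=1\}$. So one term, say of degree $h$ in $t$, dominates there. By the Newton polygon, exactly $h$ roots satisfy $|t|<1$, for every $y\in Y_Q$. Thus $n_j$ is constant. It is positive because $x_j\in\Sigma$. This proves (b).

**Step 3: constant terms.** In characteristic $0$, put $R=F$, $[a]=a$ and $\|a\|=|a|$.

In characteristic $p$, fix $s\ge1$. Let $R=W_s(F)$ be the ring of Witt vectors of length $s$, let $[a]$ be the Teichmüller lift, and put
$$\|(a_0,\dots,a_{s-1})\|=\max_i|a_i|^{1/p^i}.$$
Witt addition and subtraction are given by weighted homogeneous integer polynomials. So this is an ultrametric norm on the additive group $R$, and on bounded sets it induces the uniform structure of $F^s$.

In both cases $R$ is complete, and $a\mapsto[a]$ is uniformly continuous on bounded sets.

Call a function $u:T'(F)\to R$ *elementary* if it is a finite sum $\sum_m c_m[y^m]$ with $c_m\in R$. Here $m\in\mathbb Z^d$ in characteristic $0$, and $m\in\mathbb Z[1/p]^d$ in characteristic $p$.

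Let $N$ be a large prime different from the residue characteristic. Then $c_0=N^{-d}\sum_{\zeta\in\mu_N^d}u(\zeta y)$ for every $y$, and division by $N$ does not increase the norm. Hence
$$\|c_0\|\le\sup_{Y_{\{q\}}}\|u\|\qquad\text{for every }q .$$
So the constant term $c_0$ extends, additively and continuously, to uniform limits on $Y_Q$ of elementary functions. It is unchanged by restriction from $Y_Q$ to $Y_{\{q'\}}$ for $q'\in Q$.

For $g\in F[T]$, the trace $y\mapsto\sum_l[g(v_l(y))]$ is elementary. In characteristic $0$ this is Step 1. In characteristic $p$, its Witt coordinates are symmetric integer polynomials in the $g(v_l(y))$, hence Laurent polynomials $h_i(y)$. The trace equals $\sum_ip^i[h_i^{1/p^i}]$. This is elementary by the identity
$$[a_1+\dots+a_m]=\big([a_1^{1/p^s}]+\dots+[a_m^{1/p^s}]\big)^{p^s}\qquad\text{in }W_s(F).$$

**Step 4: cycles on $\Sigma$.** By (a) and Step 3, the partial trace $\sum_l[(\epsilon_jg)(v_l(y))]$ is a uniform limit of elementary functions on $Y_Q$. So for $g\in F[T]$ and $x\in\Sigma$ we can define $c_g(x)\in R$ as the constant term of
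$$Y_{\{\pi(x)\}}\ni y\longmapsto\sum_{l:\ \log|v_l(y)|=x}[g(v_l(y))].$$
Restricting the partial trace to $Y_{\{q\}}$ and to $Y_{\{q'\}}$ gives
$$c_g(x_j)=\sum_{x'\in U_j,\ \pi(x')=q'}c_g(x')\qquad\text{for all }q'\in Q.\tag{5}$$

By (5), $c_g$ has a constant value $c_g(\sigma)$ on the relative interior of each $d$-cell $\sigma$.

Next apply (5) at a relative interior point of a $(d-1)$-cell $\rho$, taking $q'$ on either side of $\pi(\rho)$. It shows that the sum of $c_g(\sigma)$ over the cells $\sigma\supset\rho$ projecting to one side equals the sum over those projecting to the other. Orient every $d$-cell by $\pi$. We have shown that $\sum_\sigma c_g(\sigma)\,\sigma$ is a locally finite cycle with coefficients in $R$.

Now take $q=b$, so that $L\cap\Sigma=\{x_1,\dots,x_r\}$. Let $\gamma_j\subset L$ be a small sphere around $x_j$. Linking with the cycle above is a homomorphism $\tilde H_{k-1}(\mathbb R^n\setminus\Sigma)\to R$. It sends $[\gamma_j]$ to $\pm c_g(x_j)$, with a sign independent of $j$.

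Suppose $\sum m_j[\gamma_j]=0$. Then $\sum m_jc_g(x_j)=0$ for every $g\in F[T]$. Let $g$ tend to $\epsilon_j$, using (a). By (b), we obtain $m_jn_j=0$ in $R$.

In characteristic $0$ this gives $m_j=0$. In characteristic $p$ it gives $p^s\mid m_jn_j$ for every $s$. Since $n_j$ does not depend on $s$, again $m_j=0$. This proves Proposition 4 and Theorem C. ∎

## 6. Proof of Theorem D

### Independence of the fibres

Orient the fibres of $\kappa$ by left translation from $K$. Write $x_j=g_jo$, and suppose that $\sum a_j[\kappa^{-1}(x_j)]=0$ in $H_n(G\setminus V;\mathbb C)$. For $h$ continuous on these fibres, put
$$\ell(h)=\sum_ja_j\int_Kh(g_ju)\,du,$$
where $du$ is normalized Haar measure.

If $h\in\mathcal O(G\setminus V)$, then $h$ times a left invariant holomorphic volume form is a closed $n$-form on $G\setminus V$. So $\ell(h)=0$.

Given $h_1,\dots,h_m\in\mathcal O(G\setminus V)$, consider the function
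$$K^m\ni(u_1,\dots,u_m)\longmapsto\ell\Big(g\mapsto\prod_{i}h_i(gu_i)\Big).$$
It is real analytic, because the fibres are compact, right $K$-invariant and disjoint from $V$. Each of its derivatives at the identity is the value of $\ell$ on a product of derivatives of the $h_i$. Such a product lies in $\mathcal O(G\setminus V)$, so all these derivatives vanish. Since $K^m$ is connected, the function is identically zero.

Put $\hat h(go)=\int_Kh(gu)\,du$. Integrating over $K^m$ gives
$$\sum_ja_j\prod_i\hat h_i(x_j)=0 .$$
If the functions $\hat h$ separate the points $x_j$, polynomial interpolation now gives $a_j=0$ for all $j$.

To prove that they do, we use the Ronkin function argument familiar from tori [PR]. Its use for $\mathrm{SL}_2$ was suggested in [PS].

The line bundle $\mathcal O(V)$ is topologically trivial on $\kappa^{-1}(x_1)$, which is a deformation retract of $G$. Since $G$ is Stein, the bundle is holomorphically trivial. So $V=\{f=0\}$ for some $f\in\mathcal O(G)$.

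After a left translation, two given points among the $x_j$ are $o$ and $e^{i\xi}o$, with $\xi\in\mathfrak k$. The subharmonic function
$$\mathbb C\ni\zeta\longmapsto\int_K\log|f(e^{\zeta\xi}u)|\,du$$
depends only on $t=\operatorname{Im}\zeta$. It is therefore a convex function $\mathcal N(t)$, smooth near $t=0$ and $t=1$.

The geodesic segment between the two points meets $A$. By Hurwitz's theorem, $\zeta\mapsto f(e^{\zeta\xi}u)$ has a zero in the strip $0<\operatorname{Im}\zeta<1$ for all $u$ in a nonempty open subset of $K$. So the Laplacian of the integral has positive mass in the strip, and $\mathcal N'(0)<\mathcal N'(1)$.

Put $h(g)=f(g)^{-1}\,\partial_\zeta f(e^{\zeta\xi}g)|_{\zeta=0}$. Then $h\in\mathcal O(G\setminus V)$, and $\mathcal N'(t)=\operatorname{Re}\big(i\hat h(e^{it\xi}o)\big)$ for $t=0,1$. So $\hat h$ separates the two points. This proves the independence.

For a smooth hypersurface in $G=(\mathbb C^\times)^n$, compose $\iota$ with
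$$H_{n-1}(V)\cong H_{n+1}(G,G\setminus V)\to H_n(G\setminus V).$$
Pullback is Poincaré dual to taking preimages, so the composite sends $\sum a_j[x_j]$ to $\pm\sum a_j[\kappa^{-1}(x_j)]$. Hence $\iota$ is injective.

### Failure in higher codimension

Consider the smooth irreducible curve
$$V=\Big\{\Big(z,\ z-1,\ \frac{(z-i)^3}{z-2i}\Big):z\in\mathbb C\setminus\{0,1,i,2i\}\Big\}\subset(\mathbb C^\times)^3 .$$
The numbers $|z|$ and $|z-1|$ determine $z$ up to conjugation. For $\operatorname{Im}z>0$, put $w=(z-i)/(z+i)$. Then $\operatorname{Log}$ identifies the points with parameters $z$ and $\bar z$ exactly when
$$|w|^3=\frac{|3w-1|}{|3-w|}.$$

The left side is strictly smaller at $w=0$ and strictly larger at $w=1/3$. On the circle $|w|=1/2$ it equals $1/8$, while the right side is at least $1/7$. So the solutions with $|w|<1/2$ form a nonempty compact set that avoids the punctures $w=0$ and $w=1/3$. Its image $C\subset A$ is compact, and is open in the set of double points.

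Let $\mathcal Q$ be the cokernel of the sheaf injection $\mathbb Z_A\to\operatorname{Log}_*\mathbb Z_V$. Near $C$, the indicator function of $\{\operatorname{Im}z>0\}$ defines a section of $\mathcal Q$ with support $C$. Extending it by zero shows that $H^0_c(A,\mathcal Q)\ne0$.

The map $\operatorname{Log}:V\to A$ is proper with finite fibres, so there is an exact sequence
$$0=H^0_c(V)\to H^0_c(A,\mathcal Q)\to H^1_c(A)\to H^1_c(V).$$
Thus $\iota$ is not injective. By the Künneth formula, the varieties $V\times(\mathbb C^\times)^a\times\{1\}^b$ give examples for all $2\le k\le n-1$. ∎
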